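\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Upper bounds for the dimension of harmonic and $p$-harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for $1<p\leq n$ the $p$-harmonic measure of any domain in $\R^{n}$ has Hausdorff dimension at most $n(n-1)/(n-(1-p/n)^{n-1})$. This extends Bourgain's dimension drop to the $p$-Laplacian, with a bound which tends to the sharp value $n-1$ as $p\rightarrow n$. For harmonic measure in $\R^{3}$ it gives $27/13$. The proof rests on an entropy inequality for a non-convex Hamilton--Jacobi flow which preserves $p$-subharmonicity.
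\end{abstract}

\section{Introduction}

How large the dimension of harmonic measure can be is an old question of potential theory. In the plane it is at most one, by Makarov \cite{Ma} for simply connected domains and by Jones and Wolff \cite{JW} in general. In $\R^{n}$, $n\geq 3$, Bourgain \cite{Bo} proved that it is at most $n-b_{n}$ with some $b_{n}>0$, and Wolff \cite{W} showed that it can exceed $n-1$. Bishop \cite{Bi} conjectured the bound
\begin{equation}
n-1+\frac{n-2}{n-1}.  \label{bishop}
\end{equation}
The first explicit estimates of $b_{n}$ were very small (cf. \cite{BG},\cite{ABG}). Recently $b_{n}\geq 2/3$ was proved in \cite{Gap}. Badger and Jain \cite{BJ} obtained the bound $n-1+e^{-2}-\delta _{0}$ with an absolute constant $\delta _{0}>0$, and a bound below $2.083$ in $\R^{3}$.

The same question is asked for the $p$-Laplacian. Here $p$-harmonic measure means the Riesz measure of a positive $p$-harmonic function vanishing on the boundary. For $p\geq n$ it is carried by a set of $\sigma $-finite $(n-1)$-dimensional measure, by Akman, Lewis and Vogel \cite{ALV} (under a fatness condition if $p=n$). For $p<n$ the dimension can exceed $n-1$, as the snowflakes of \cite{BL} and \cite{LNV} show. For $p<n$, $p\neq 2$, we know of no published bound below $n$ for general domains. In particular it has been open whether the largest possible dimension tends to $n-1$ as $p$ increases to $n$, even in the plane.

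We answer these questions for the whole range $1<p\leq n$. The general statements are in Sections \ref{sorder} and \ref{sdim}; here are two special cases. The $p$-harmonic measure $\mu $ of any planar domain satisfies
\begin{equation}
\dim \mu \leq \frac{4}{2+p},\qquad 1<p\leq 2,  \label{plane}
\end{equation}
and the harmonic measure $\omega $ of any domain in $\R^{3}$ satisfies
\begin{equation}
\dim \omega \leq \frac{27}{13}=2.0769\ldots  \label{space}
\end{equation}
Both are instances of the bound
\begin{equation}
D(n,p)=\frac{n(n-1)}{n-\left( 1-p/n\right) ^{n-1}}.  \label{D}
\end{equation}

Since $D(n,n)=n-1$, the bound is sharp at $p=n$ and contains the dimension estimate of Jones and Wolff. For $p<n$ it is smaller than $n-1+\frac{n-p}{n-1}$, the analogue of (\ref{bishop}). The estimate (\ref{space}) improves on the bound of \cite{BJ} in $\R^{3}$. We do not claim that (\ref{D}) is sharp for $p<n$. Also, $D(n,2)-(n-1)$ is less than $e^{-2}$ but tends to it, so for $p=2$ and very large $n$ the bound of \cite{BJ} remains slightly better.

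The starting point is the fact, due to Stein and Weiss \cite{SW}, that $|\nabla u|^{(n-2)/(n-1)}$ is subharmonic when $u$ is harmonic. We use the corresponding power of the gradient as a Hamiltonian, and evolve the function across the boundary by
\begin{equation}
\partial _{s}V=\frac{1}{\theta }|\nabla V|^{\theta },\qquad \theta \text{ slightly larger than }\frac{n-p}{n-1}.  \label{flow0}
\end{equation}
For $\theta =1$ this is the sup-convolution over balls, familiar from Caffarelli's work \cite{Ca}. For $\theta <1$ the Hamiltonian is not convex, but subsolutions are still preserved. A weighted version of $\int |\nabla V|^{p}/V$ counts, on a logarithmic scale, the levels through which the flux passes. Theorem \ref{tent} bounds the rate at which this count changes. Following the flux through level sets is also the approach of \cite{BJ}, where the constant $e^{-2}$ appears. Shocks are treated by the entropy method of conservation laws.

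Section \ref{sdef} fixes the notation. The flow is studied in Section \ref{sflow} and the entropy inequality is proved in Section \ref{sent}. Section \ref{sorder} bounds the order of vanishing at typical points, and Section \ref{sdim} turns this into (\ref{D}).

\section{Basic definitions}

\label{sdef}Throughout, $n\geq 2$ and $1<p\leq n$. Balls $B(x,r)$ are open and $B_{r}=B(0,r)$. We write $A_{0}(\xi )=|\xi |^{p-2}\xi $ and $\Delta _{p}u=\dv A_{0}(\nabla u)$.

\begin{definition}
Let $O\subset \R^{n}$ be open. A function $u\in W_{loc}^{1,p}(O)$ is a \emph{subsolution} if $\mu =\Delta _{p}u$ is a non-negative measure, called its \emph{Riesz measure}. We always take the upper semicontinuous representative of $u$, which is $p$-subharmonic and locally bounded above (cf. \cite{HKM}).
\end{definition}

\begin{definition}
\label{dpm}A \emph{$p$-harmonic measure} is the Riesz measure $\mu $ of a subsolution $u\geq 0$ such that $\mu (\{u>0\})=0$.
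\end{definition}

\begin{remark}
\label{rex}Let $u$ be positive and $p$-harmonic in $\Omega \cap O$, with zero boundary values on $\partial \Omega \cap O$, continuously or in the Sobolev sense. Extended by zero, it is a subsolution with $\mu $ supported on $\partial \Omega $. It vanishes there outside a set of zero $p$-capacity, and $\mu $ does not charge such sets. So Definition \ref{dpm} covers the measures of \cite{BL},\cite{LNV},\cite{ALV}. For $p=2$, taking for $u$ the Green function of an arbitrary Greenian domain, away from its pole, we get the classical harmonic measure on the finite boundary.
\end{remark}

\begin{definition}
The dimension of a measure is
\begin{equation*}
\dim \mu =\inf \left\{ \dim _{H}E:E\text{ is Borel, }\mu (O\setminus E)=0\right\} .
\end{equation*}
\end{definition}

\begin{definition}
We fix a real number $N>n$, which tends to $n$ at the very end, and put
\begin{equation*}
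\theta =\frac{N-p}{N-1},\qquad \kappa =\frac{1-\theta }{\theta },\qquad \beta =\left( 1-\frac{p}{N}\right) ^{N-1}.
\end{equation*}
Thus $0<\theta <1$, $\ 1-\theta =\frac{p-1}{N-1}$ and $p-\theta =N(1-\theta )$.
\end{definition}

Both $A_{0}$ and the Hamiltonian in (\ref{flow0}) are singular at the origin, so we smooth them there.

\begin{definition}
Fix a smooth $\tau _{0}:[0,\infty )\rightarrow \lbrack 0,1]$, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty )$. For $0<\delta <1$ let $\tau (g)=\tau _{0}(g/\delta )$, and define $a(g)$ and $H(g)$ by
\begin{equation*}
ga^{\prime }=(p-2)\tau a,\qquad gH^{\prime \prime }=\left( 1-(2-\theta )\tau \right) H^{\prime },
\end{equation*}
with $a=g^{p-2}$ and $H=g^{\theta }/\theta $ for $g\geq \delta $. We set $A(\xi )=A_{\delta }(\xi )=a(|\xi |)\xi $ and $H(\xi )=H(|\xi |)$.
\end{definition}

Near zero $a$ is constant and $H$ is quadratic, so $A$ and $H$ are smooth on $\R^{n}$.

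\begin{lemma}
\label{lreg}The matrix $DA$ is positive definite and $|A-A_{0}|\leq \delta ^{p-1}$. For $g>0$
\begin{equation}
\frac{g^{\theta }}{\theta }\leq H(g)\leq \frac{g^{\theta }+\delta ^{\theta }}{\theta },\qquad 0<gH^{\prime }(g)\leq \theta H(g).  \label{Hb}
\end{equation}
Moreover $A(\xi )=\Lambda (|\xi |)\nabla H(\xi )$, where $\Lambda =ga/H^{\prime }$ is positive and non-decreasing.
\end{lemma}

\begin{proof}
The logarithms of $ga$, $g^{1-\theta }H^{\prime }$ and $\Lambda $ have derivatives $1+(p-2)\tau >0$, $(2-\theta )(1-\tau )\geq 0$ and $(p-\theta )\tau \geq 0$ with respect to $\log g$. The first gives the claims on $A$ and the third the claim on $\Lambda $. The second gives $0<H^{\prime }\leq g^{\theta -1}$, and (\ref{Hb}) follows by integrating from $\delta $.
\end{proof}

The next lemma collects standard facts. It includes the case $\delta =0$.

\begin{lemma}
\label{lstd}Let $v_{j}\geq 0$ be locally uniformly bounded functions in $W_{loc}^{1,p}$ with $\dv A_{\delta _{j}}(\nabla v_{j})\geq 0$, where $0\leq \delta _{j}<1$.\newline
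1. The gradients $\nabla v_{j}$ are bounded in $L_{loc}^{p}$.\newline
2. With $C=C(n,p)$, for every $M\geq 0$ and every ball $B(x,2t)$ in the domain,
\begin{equation*}
\sup_{B(x,t)}(v_{j}-M)_{+}\leq C\left( t^{-n}\int_{B(x,2t)}(v_{j}-M)_{+}^{p}\right) ^{1/p}+C\delta _{j}t.
\end{equation*}
3. If $\delta _{j}\rightarrow 0$ and $v_{j}\rightarrow v$ in $L_{loc}^{1}$, then $\nabla v_{j}\rightarrow \nabla v$ locally in measure and $A_{\delta _{j}}(\nabla v_{j})\rightarrow A_{0}(\nabla v)$ in $L_{loc}^{1}$.
\end{lemma}

\begin{proof}
We have $A_{\delta }(\xi )\cdot \xi \geq |\xi |^{p}-\delta ^{p}$ and $|A_{\delta }(\xi )|\leq |\xi |^{p-1}+\delta ^{p-1}$. So the first two statements are Caccioppoli's inequality and the local maximum estimate of \cite{Se}.

For the third we argue as in \cite{BM}. By the first statement the measures $\dv A_{\delta _{j}}(\nabla v_{j})$ have locally bounded mass. Test them with a cutoff $\chi \geq 0$ times the truncation of $v_{j}-v$ at heights $\pm k$. This gives
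\begin{equation*}
\limsup_{j}\int_{|v_{j}-v|<k}\chi \left( A_{0}(\nabla v_{j})-A_{0}(\nabla v)\right) \cdot \nabla (v_{j}-v)\leq Ck
\end{equation*}
for every $k>0$. Strict monotonicity of $A_{0}$ yields convergence in measure, and the $L^{p}$ bound yields the rest.
\end{proof}

\section{A flow of subsolutions}

\label{sflow}In this section and the next one $\delta $ is fixed.

\begin{definition}
An \emph{initial function} is a smooth $v\geq \delta ^{\theta /2}$ on $\R^{n}$, with bounded derivatives of every order at least one, such that $\dv A(\nabla v)>0$ on some closed ball and $D^{2}v\geq 0$ outside it. Its \emph{flow} is the Lipschitz viscosity solution of
\begin{equation}
\partial _{s}V=H(\nabla V),\qquad V(\cdot ,0)=v.  \label{flow}
\end{equation}
We write $g=|\nabla V|$. Gradients and divergences are taken in $x$.
\end{definition}

Existence, uniqueness, comparison and stability for (\ref{flow}) are classical (cf. \cite{Ba}). The further properties that we need are the following.

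\begin{theorem}
\label{tflow}Let $V$ be the flow of an initial function $v$, and $0<s\leq 1$.\newline
1. For all $x$ and all $t>0$
\begin{equation}
v(x)\leq V(x,s)\leq \max_{|y-x|\leq t}v(y)+\kappa s^{1+1/\kappa }t^{-1/\kappa }+\delta ^{\theta }/\theta .  \label{Vb}
\end{equation}
2. $\kappa sg^{\theta }\leq V$ for almost every $x$.\newline
3. $\dv A(\nabla V(\cdot ,s))\geq 0$.\newline
4. $\nabla V\in BV_{loc}(\R^{n}\times (0,1))$. At $\mathcal{H}^{n}$-almost every jump point the normal is a multiple of some $(\mathbf{n},\sigma )$ with $|\mathbf{n}|=1$. The traces $\xi ^{\pm }$ of $\nabla V$ on the sides of $\pm (\mathbf{n},\sigma )$ satisfy, for some $m>0$,
\begin{gather}
\xi ^{+}-\xi ^{-}=m\mathbf{n},\qquad H(\xi ^{+})-H(\xi ^{-})=m\sigma ,  \label{RH} \\
\nabla H(\xi ^{-})\cdot \mathbf{n}\leq \sigma \leq \nabla H(\xi ^{+})\cdot \mathbf{n}.  \label{lax}
\end{gather}
\end{theorem}

We begin with a strict form of the refined Kato inequality. This is the only place where $N$ is compared with the dimension. For a unit vector $e$ and $\gamma \geq 0$ put
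\begin{equation*}
G(\xi )=A(\xi )+\gamma (e\cdot \xi )e,\qquad b=DG.
\end{equation*}

\begin{lemma}
\label{lkato}For each $L$ there are $\gamma _{0},C>0$ such that for all $|\xi |\leq L$, $0\leq \gamma \leq \gamma _{0}$, all unit vectors $e$ and all symmetric matrices $M$
\begin{equation*}
\tr\left( D^{2}H(\xi )\,M\,b(\xi )\,M\right) \geq -C\left( \tr b(\xi )M\right) ^{2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let first $\gamma =0$, and choose coordinates in which $\xi $ lies on the first axis. Up to positive factors, $b$ and $D^{2}H$ are $\mathrm{diag}(P,1,\ldots ,1)$ and $\mathrm{diag}(Q,1,\ldots ,1)$, where
\begin{equation*}
P=1+(p-2)\tau >0,\qquad Q=1-(2-\theta )\tau .
\end{equation*}
The expression $Q+P/(N-1)$ is affine in $\tau $, positive at $\tau =0$ and zero at $\tau =1$. Hence $Q\geq -P/(N-1)$.

Let $M^{\prime }$ be $M$ without its first row and column. If $\tr bM=0$, then $PM_{11}=-\tr M^{\prime }$, so $P^{2}M_{11}^{2}\leq (n-1)|M^{\prime }|^{2}$. The left hand side is then a positive multiple of
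\begin{eqnarray*}
&&QPM_{11}^{2}+(Q+P)\sum_{j>1}M_{1j}^{2}+|M^{\prime }|^{2} \\
&\geq &\frac{N-n}{N-1}|M^{\prime }|^{2}+\frac{N-2}{N-1}P\sum_{j>1}M_{1j}^{2},
\end{eqnarray*}
which is positive unless $M=0$. By compactness there is a $C$ for which $\tr(D^{2}H\,MbM)+C(\tr bM)^{2}$ is a positive definite form for all $|\xi |\leq L$. It stays positive definite for small $\gamma $.
\end{proof}

\begin{proposition}
\label{psub}There is a $\gamma _{0}>0$, depending on $v$ and $\delta $, such that $\dv G(\nabla V(\cdot ,s))\geq 0$ for all $0<s\leq 1$, $0\leq \gamma \leq \gamma _{0}$ and unit vectors $e$.
\end{proposition}

\begin{proof}
Let $L=\sup |\nabla v|$. Take $\gamma _{0}$ from Lemma \ref{lkato}, and so small that $\dv G(\nabla v)\geq 0$ on $\R^{n}$. This is possible by the definition of an initial function. For $\varepsilon >0$ consider
\begin{equation*}
\partial _{s}U=H(\nabla U)+\varepsilon \dv G(\nabla U),\qquad U(\cdot ,0)=v.
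\end{equation*}
Each first derivative of $U$ solves a linear parabolic equation with no zero order term. So $|\nabla U|\leq L$, and $\partial _{s}U$ is bounded uniformly in $\varepsilon \leq 1$. The equation is uniformly parabolic for such gradients. By \cite[Chapter V]{LSU}, applied to $U-v$, it has a smooth solution whose derivatives of positive order are bounded on $\R^{n}\times \lbrack 0,1]$.

Put $q=\dv G(\nabla U)=\tr bD^{2}U$ and $\mathcal{L}\varphi =\dv(b\nabla \varphi )$, with $b=b(\nabla U)$. Then $\mathcal{L}(\partial _{k}U)=\partial _{k}q$ and $\mathcal{L}(\partial _{s}U)=\partial _{s}q$. Therefore
\begin{eqnarray*}
\partial _{s}q &=&\varepsilon \mathcal{L}q+\nabla H\cdot \nabla q+\tr\left( D^{2}H\,D^{2}U\,b\,D^{2}U\right) \\
&\geq &\varepsilon \mathcal{L}q+\nabla H\cdot \nabla q-Cq^{2}.
\end{eqnarray*}
Since $q$ is bounded and initially non-negative, the maximum principle gives $q\geq 0$.

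As $\varepsilon \rightarrow 0$ we have $U\rightarrow V$ locally uniformly. The limit does not depend on $\gamma $ or $e$, by uniqueness for (\ref{flow}). Fix $s$. The measures $q\,dx$ have locally bounded mass, so for any cutoff $\chi \geq 0$
\begin{equation*}
\int \chi \left( G(\nabla U)-G(\nabla V)\right) \cdot \nabla (U-V)\rightarrow 0.
\end{equation*}
Thus $\nabla U\rightarrow \nabla V$ in $L_{loc}^{2}$, and the inequality $q\geq 0$ passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{tflow}]
1. The lower bound holds since $H\geq 0$. For $c>0$, Young's inequality and (\ref{Hb}) give
\begin{equation*}
H(\xi )\leq c|\xi |+h,\qquad h=\kappa c^{-1/\kappa }+\delta ^{\theta }/\theta .
\end{equation*}
The solution for the larger Hamiltonian is $\max_{|y-x|\leq cs}v(y)+sh$. Compare the two solutions and take $c=t/s$.

2. We use the scaling argument of B\'{e}nilan and Crandall \cite{BC}. By (\ref{Hb}), $H(g)/g^{\theta }$ is non-increasing. So for $k>1$ the function $kV(x,k^{\theta -1}s)$ is a supersolution of (\ref{flow}), with initial value $kv\geq v$. It therefore dominates $V$. Differentiating at $k=1$ we get
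\begin{equation*}
V\geq (1-\theta )sH(\nabla V)\geq \kappa sg^{\theta }
\end{equation*}
almost everywhere in $(x,s)$. This bounds $|\nabla V|$ by a continuous function, so it holds for every $s$.

3. This is Proposition \ref{psub} with $\gamma =0$.

4. By Proposition \ref{psub}, $\gamma _{0}\partial _{ee}V(\cdot ,s)$ is the difference of the non-negative measures $\dv G(\nabla V)$ and $\dv A(\nabla V)$. These are divergences of bounded fields, so their masses are locally bounded uniformly in $s$. As $e$ is arbitrary, the same is true of $D^{2}V(\cdot ,s)$. Since $\partial _{s}\nabla V=\nabla (H(\nabla V))$, we obtain $\nabla V\in BV_{loc}$ in space and time.

At a jump point the blow-ups of $V$ converge to a continuous function $V_{0}$, which is linear with space-time gradients $(\xi ^{\pm },H(\xi ^{\pm }))$ on two half spaces. Continuity gives the form of the normal and (\ref{RH}), with $m\neq 0$. By 3, $(A(\xi ^{+})-A(\xi ^{-}))\cdot \mathbf{n}\geq 0$ at almost every jump point, so $m>0$.

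Thus $V_{0}$ is the maximum of the two linear functions, and each of their convex combinations touches it from below at the origin. By stability $V_{0}$ is a viscosity solution. Hence
\begin{equation*}
H(\xi ^{-})+rm\sigma \geq H(\xi ^{-}+rm\mathbf{n}),\qquad 0\leq r\leq 1,
\end{equation*}
with equality at both ends. Differentiating there gives (\ref{lax}).
\end{proof}

\section{The entropy inequality}

\label{sent}For the flow $V$ of an initial function we write
\begin{equation*}
F=\frac{g^{p}}{V},\qquad X=\frac{sg^{\theta }}{V}.
\end{equation*}
By Theorem \ref{tflow}, $0\leq X\leq 1/\kappa $.

\begin{theorem}
\label{tent}Let $W\in C^{1}([0,1/\kappa ])$ vanish for $X\leq \delta ^{\theta /2}$. Put
\begin{equation}
f(X)=XW(X)+\left( \frac{p}{\theta }-1\right) \int_{0}^{X}W,  \label{f}
\end{equation}
and let $f_{\ast }\geq \max f$. Then, as distributions on $\R^{n}\times (0,1)$,
\begin{equation*}
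s\,\partial _{s}\left( FW(X)\right) +\dv\left( (f_{\ast }-f(X))A(\nabla V)\right) \geq FX\left( (1-\kappa X)W^{\prime }+\frac{p-1}{\theta }W\right) .
\end{equation*}
\end{theorem}

\begin{proof}
Consider
\begin{equation*}
\rho =FW(X),\qquad d=\frac{f_{\ast }-f(X)}{s}\geq 0
\end{equation*}
as functions of the three variables $(g,V,s)$. If $g\leq \delta $, then $X\leq \delta ^{\theta /2}$, because $V\geq \delta ^{\theta /2}$. There $\rho =0$ and $d=f_{\ast }/s$. So $\rho $ and $dA$ are $C^{1}$ functions of $(\nabla V,V,s)$. In the two identities below we may therefore assume that $H=g^{\theta }/\theta $ and $a=g^{p-2}$.

From (\ref{f}) we have $\theta f^{\prime }=pW+\theta XW^{\prime }$. Hence $\rho _{g}=\theta f^{\prime }g^{p-1}/V$ and $d_{g}=-\theta f^{\prime }g^{\theta -1}/V$, which gives
\begin{equation}
\rho _{g}H^{\prime }+ga\,d_{g}=0.  \label{id1}
\end{equation}
Next,
\begin{equation*}
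\rho _{s}=\frac{FX}{s}W^{\prime },\qquad \rho _{V}H=-\frac{FX}{\theta s}(W+XW^{\prime }),\qquad d_{V}\,ag^{2}=\frac{FX}{s}f^{\prime },
\end{equation*}
and these add up to
\begin{equation}
\rho _{s}+\rho _{V}H+d_{V}\,ag^{2}=\frac{FX}{s}\left( (1-\kappa X)W^{\prime }+\frac{p-1}{\theta }W\right) .  \label{id2}
\end{equation}

We compute the measure $\partial _{s}\rho +\dv(dA)$ by the chain rule in $BV$ (cf. \cite[Theorem 3.96]{AFP}). Write $\xi =\nabla V$ and $\nu =\xi /g$, and let $\widetilde{D}$ denote the diffuse part of a derivative. The equation $\partial _{s}\xi =\nabla (H(\xi ))$ gives $\widetilde{D}_{s}\xi _{i}=H^{\prime }\nu _{k}\widetilde{D}_{i}\xi _{k}$. So the diffuse part of our measure is
\begin{equation*}
\left( \rho _{g}H^{\prime }+ga\,d_{g}\right) \nu _{i}\nu _{k}\widetilde{D}_{i}\xi _{k}+d\,\widetilde{D}_{i}A_{i}(\xi )+\left( \rho _{s}+\rho _{V}H+d_{V}\,ag^{2}\right) dx\,ds.
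\end{equation*}
The first term vanishes by (\ref{id1}). The second is non-negative, since $\widetilde{D}_{i}A_{i}(\xi )$ is the restriction of the non-negative measure $\dv A(\xi )$ to the complement of the jump set. The third is given by (\ref{id2}).

It remains to show that the jump part is non-negative. Let $[\,\cdot \,]$ denote the value at $\xi ^{+}$ minus the value at $\xi ^{-}$; note that $V$ and $s$ do not jump. The density of the jump part is a positive multiple of $\sigma \lbrack \rho ]+[dA]\cdot \mathbf{n}$. Now $dA=d\Lambda \nabla H$ with $d\Lambda \geq 0$, so (\ref{lax}) gives
\begin{equation*}
\sigma \lbrack \rho ]+[dA]\cdot \mathbf{n}\geq \sigma \lbrack \rho +d\Lambda ].
\end{equation*}
By (\ref{id1}) and Lemma \ref{lreg},
\begin{equation*}
\partial _{g}(\rho +d\Lambda )=d\Lambda ^{\prime }\geq 0
\end{equation*}
on the whole range $X\leq 1/\kappa $. By (\ref{RH}), $\sigma $ has the sign of $[g]$, because $H$ is increasing. Hence $\sigma \lbrack \rho +d\Lambda ]\geq 0$.
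\end{proof}

The right hand side in Theorem \ref{tent} vanishes for the following weight.

\begin{lemma}
\label{lw}Let $w(X)=(1-\kappa X)^{N-1}$. Then
\begin{equation*}
(1-\kappa X)w^{\prime }+\frac{p-1}{\theta }w=0,
\end{equation*}
and the function (\ref{f}) formed with $W=w$ has maximum $1+\beta /(N\kappa )$ on $[0,1/\kappa ]$.
\end{lemma}

\begin{proof}
The equation follows from $\kappa (N-1)=(p-1)/\theta $. Put $y=1-\kappa X$. Since $p/\theta -1=N\kappa $ and $1+\kappa =1/\theta $,
\begin{equation*}
f=\frac{(1-y)y^{N-1}}{\kappa }+1-y^{N}=1+\frac{1}{\kappa }\left( y^{N-1}-\frac{y^{N}}{\theta }\right) .
\end{equation*}
This is largest at $y=\theta (N-1)/N=1-p/N$, where it equals $1+\beta /(N\kappa )$.
\end{proof}

\section{The order of vanishing}

\label{sorder}The Riesz measure does not charge the points where a non-negative subsolution vanishes too fast.

\begin{theorem}
\label{torder}Let $u\geq 0$ be a subsolution in $O$ with Riesz measure $\mu $, and let $\lambda >0$. Suppose that there are a compact set $E\subset O$ with $\mu (E)>0$ and constants $C_{0},t_{0}>0$ such that
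\begin{equation}
\sup_{B(x,t)}u\leq C_{0}t^{\lambda }\qquad \text{for all }x\in E,\ 0<t<t_{0}.  \label{van}
\end{equation}
Then
\begin{equation*}
n-p+(p-1)\lambda \leq D(n,p).
\end{equation*}
\end{theorem}

We replace $E$ by a small piece of positive measure, translate and rescale. We may then assume that $E\subset B_{1}$ and $\overline{B_{4}}\subset O$. Fix $0<\eta <1/3$. Choose a smooth $\chi $ supported in $B_{1}$, with $0\leq \chi \leq 1$ and $\chi =1$ on $E$, such that
\begin{equation*}
m_{0}:=\int \chi \,d\mu \quad \text{satisfies}\quad \mu (E)\geq (1-\eta )m_{0}.
\end{equation*}
In this section constants may depend on $u,E,\lambda ,N,\eta ,\chi $, but not on $\delta $ or on the parameter $s_{1}$ introduced below.

\begin{proposition}
\label{papp}For all small $\delta $ there are initial functions $v=v_{\delta }$, locally bounded uniformly in $\delta $, such that $v\rightarrow u$ in $L^{p}(B_{2})$ as $\delta \rightarrow 0$.
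\end{proposition}

\begin{proof}
Let $K=1+\sup_{B_{4}}u$. Put $\widetilde{u}=\max \{u,K(|x|-2)\}$ in $B_{4}$ and $\widetilde{u}=K(|x|-2)$ outside. This is a non-negative subsolution on $\R^{n}$. It equals $u$ in $B_{2}$, and it equals the cone for $|x|\geq 3$.

Let $\phi _{\delta }$ be a standard mollifier and $m_{\delta }=\phi _{\delta }\ast \Delta _{p}\widetilde{u}+\delta >0$. Let $\Phi $ be the primitive of $A$ which equals $|\xi |^{p}/p$ for $|\xi |\geq \delta $. Among the functions in $\widetilde{u}+W_{0}^{1,p}(B_{6})$ let $z$ be the unique minimizer of
\begin{equation*}
\int_{B_{6}}\Phi (\nabla z)+m_{\delta }\,\delta \log \cosh (z/\delta ).
\end{equation*}
Comparison with $\min \{|z|,4K\}$ shows that $0\leq z\leq 4K$. The minimizer solves
\begin{equation*}
\dv A(\nabla z)=m_{\delta }\tanh (z/\delta ).
\end{equation*}
It is smooth in $B_{6}$ by \cite{To} and Schauder theory, and positive by the strong maximum principle. So $\dv A(\nabla z)>0$.

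We have $|\Phi (\xi )-|\xi |^{p}/p|\leq \delta ^{p}$ and $|\delta \log \cosh (y/\delta )-y|\leq \delta $ for $y\geq 0$. Also $\phi _{\delta }\ast A_{0}(\nabla \widetilde{u})\rightarrow A_{0}(\nabla \widetilde{u})$ in $L^{p/(p-1)}(B_{6})$. Comparing the energies of $z$ and $\widetilde{u}$ therefore gives
\begin{equation*}
\int_{B_{6}}\frac{|\nabla z|^{p}-|\nabla \widetilde{u}|^{p}}{p}-A_{0}(\nabla \widetilde{u})\cdot \nabla (z-\widetilde{u})\leq o(1)\left( 1+\Vert \nabla (z-\widetilde{u})\Vert _{p}\right) .
\end{equation*}
So $\nabla z$ is bounded in $L^{p}$, and by strict convexity $z\rightarrow \widetilde{u}$ in $L^{p}(B_{6})$.

In a neighbourhood of the annulus $4\leq |x|\leq 5$ the functions $m_{\delta }$ converge smoothly. The $C^{1,\alpha }$ estimates of \cite{To}, which are uniform in $\delta $, give $z\rightarrow \widetilde{u}$ in $C^{1}$ there. In this region $\widetilde{u}\geq K$ and $|\nabla \widetilde{u}|=K$, so Schauder estimates improve the convergence to $C^{2}$. Also $\Delta _{p}\widetilde{u}>0$ on the annulus. Take a smooth cutoff $\psi $ equal to $1$ on $B_{4}$ and supported in $B_{5}$. For small $\delta $ the function
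\begin{equation*}
v=\psi z+(1-\psi )\widetilde{u}+\delta ^{\theta /2}
\end{equation*}
has all the required properties.
\end{proof}

Let $V$ be the flow of $v_{\delta }$. By (\ref{Vb}), Theorem \ref{tflow}.3 and Lemma \ref{lstd}.1,
\begin{equation}
\int_{B_{1}}g^{p}\,dx\leq C\qquad \text{for all }0<s\leq 1.  \label{cac}
\end{equation}
Apply Lemma \ref{lstd}.2 to $v$ with $M=\sup_{B(x,2t)}u$. For each $t_{1}>0$ we get
\begin{equation}
\max_{|y-x|\leq t}v(y)\leq \sup_{B(x,2t)}u+o(1)\qquad \text{as }\delta \rightarrow 0,  \label{hart}
\end{equation}
uniformly in $|x|\leq 3/2$ and $t_{1}\leq t\leq 1/4$.

\begin{proposition}
\label{plim}As $(\delta ,s)\rightarrow (0,0)$,
\begin{equation*}
-\int A(\nabla V)\cdot \nabla \chi \,dx\rightarrow m_{0},\qquad \int X|A(\nabla V)||\nabla \chi |\,dx\rightarrow 0.
\end{equation*}
\end{proposition}

\begin{proof}
By (\ref{Vb}), (\ref{hart}) and upper semicontinuity, $\limsup V\leq u$ in $B_{3/2}$. Since $V\geq v$ and $v\rightarrow u$, we get $V\rightarrow u$ in $L^{1}(B_{3/2})$. Lemma \ref{lstd}.3 gives the first limit, and also $\nabla V\rightarrow \nabla u$ in measure on $B_{1}$.

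On $\{u>0\}$ we have $X\rightarrow 0$ in measure. On $\{u=0\}$ we have $\nabla u=0$ almost everywhere, so $A(\nabla V)\rightarrow 0$ in measure there. As $X\leq 1/\kappa $ and $A(\nabla V)$ is bounded in $L^{p/(p-1)}(B_{1})$, the second limit follows.
\end{proof}

The hypothesis (\ref{van}) enters only in the next estimate. Put
\begin{equation*}
\ell =\frac{\lambda (1+\kappa )}{1+\kappa \lambda },\qquad q_{\eta }=\frac{(1-3\eta )^{p}}{(1+4\eta )^{p-1}}.
\end{equation*}

\begin{proposition}
\label{plow}There are $s_{0},C>0$ with the following property. For each $0<s_{1}<s_{0}$ and all sufficiently small $\delta $, depending on $s_{1}$,
\begin{equation*}
\int \chi F\,dx\geq q_{\eta }m_{0}\,\ell \log \frac{1}{s}-C\qquad \text{for all }s_{1}\leq s\leq s_{0}.
\end{equation*}
\end{proposition}

\begin{proof}
Take $t=s^{(1+\kappa )/(1+\kappa \lambda )}$, so that $t^{\lambda }=s^{1+1/\kappa }t^{-1/\kappa }=s^{\ell }$. Choose $s_{0}$ so that $t<\min \{1/4,t_{0}/2\}$ for $s\leq s_{0}$. By (\ref{Vb}), (\ref{hart}) and (\ref{van}), for small $\delta $
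\begin{equation}
V(x,s)\leq C_{1}s^{\ell }\qquad \text{for }x\in E,\ s_{1}\leq s\leq s_{0}.  \label{small}
\end{equation}

Since $\nabla u=0$ almost everywhere on $\{u=0\}$, there is a $c_{0}>0$ with
\begin{equation}
\int_{u<2c_{0}}|\nabla u|^{p-1}|\nabla \chi |\leq \frac{\eta m_{0}}{2}.  \label{c0}
\end{equation}
Test $\Delta _{p}u\geq 0$ with $\chi \min \{u,c\}$, and use $-\int A_{0}(\nabla u)\cdot \nabla \chi =m_{0}$. For $c\leq 2c_{0}$ this gives
\begin{equation}
\int_{u<c}\chi |\nabla u|^{p}\leq cm_{0}+\int (c-u)_{+}A_{0}(\nabla u)\cdot \nabla \chi \leq (1+\eta )m_{0}c.  \label{en}
\end{equation}

Now let $s_{1}\leq s\leq s_{0}$ and $C_{1}s^{\ell }/\eta \leq c\leq c_{0}$. The set $\{V<c\}$ is contained in the union of $\{u<(1+\eta )c\}$ and $\{|u-v|>C_{1}s_{1}^{\ell }\}$. The measure of the second set in $B_{1}$ tends to zero with $\delta $. So by (\ref{c0}) and (\ref{en}), for small $\delta $ and all such $s$ and $c$,
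\begin{equation}
\int_{V<c}|\nabla u|^{p-1}|\nabla \chi |\leq \eta m_{0},\qquad \int_{V<c}\chi |\nabla u|^{p}\leq (1+4\eta )m_{0}c.  \label{two}
\end{equation}

Put $\Gamma (c)=\int_{V<c}\chi g^{p}$, and test $\Delta _{p}u=\mu $ with the Lipschitz function $\chi (c-V)_{+}$. By (\ref{small}), (\ref{two}) and H\"{o}lder's inequality,
\begin{eqnarray*}
(1-\eta )^{2}m_{0}c &\leq &\int \chi (c-V)_{+}\,d\mu \\
&=&\int_{V<c}\chi A_{0}(\nabla u)\cdot \nabla V-\int (c-V)_{+}A_{0}(\nabla u)\cdot \nabla \chi \\
&\leq &\left( (1+4\eta )m_{0}c\right) ^{1-1/p}\Gamma (c)^{1/p}+\eta m_{0}c.
\end{eqnarray*}
Hence $\Gamma (c)\geq q_{\eta }m_{0}c$. Finally,
\begin{equation*}
\int \chi F\,dx=\int_{0}^{\infty }\Gamma (c)\frac{dc}{c^{2}}\geq q_{\eta }m_{0}\log \frac{\eta c_{0}}{C_{1}s^{\ell }},
\end{equation*}
which is also true if the range of $c$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{torder}]
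Let $\zeta (X)$ be a smooth non-decreasing function, equal to $0$ for $X\leq \delta ^{\theta /2}$ and to $1$ for $X\geq 2\delta ^{\theta /2}$. We apply Theorem \ref{tent} with
\begin{equation*}
W=\zeta \cdot (w+\eta ),\qquad f_{\ast }=1+\frac{\beta }{N\kappa }+\frac{\eta p}{\theta \kappa }.
\end{equation*}
The expression (\ref{f}) is linear and increasing in $W$. So Lemma \ref{lw} gives $f\leq f_{\ast }$, and $0\leq f\leq CX$. Since $\zeta ^{\prime }\geq 0$, the same lemma gives
\begin{equation*}
(1-\kappa X)W^{\prime }+\frac{p-1}{\theta }W\geq c_{2}\zeta ,\qquad c_{2}=\frac{\eta (p-1)}{\theta }.
\end{equation*}

Put $T=\log (1/s)$ and
\begin{equation*}
I(T)=\int \chi F\,dx,\qquad J(T)=\int \chi FW(X)\,dx,\qquad R(T)=\int \chi FX\zeta (X)\,dx.
\end{equation*}
Testing the entropy inequality with $\chi $ gives, in the sense of distributions,
\begin{equation*}
J^{\prime }\leq -\int (f_{\ast }-f(X))A(\nabla V)\cdot \nabla \chi \,dx-c_{2}R.
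\end{equation*}
By Proposition \ref{plim} we can decrease $s_{0}$ so that, for all small $\delta $ and all $T\geq T_{0}=\log (1/s_{0})$,
\begin{equation}
J^{\prime }\leq Z-c_{2}R,\qquad Z=(f_{\ast }+\eta )m_{0}.  \label{ode}
\end{equation}

Next, $F=Xg^{p-\theta }/s$. By (\ref{cac}) we have $0\leq J\leq C/s$, so $J$ is bounded near $T_{0}$ uniformly in $\delta $. Together with (\ref{ode}) this gives, almost everywhere,
\begin{equation}
J(T)\leq C+ZT.  \label{Jup}
\end{equation}

Fix $s_{1}<s_{0}$ and let $T_{1}=\log (1/s_{1})$. Bernoulli's inequality shows that
\begin{equation*}
1-W\leq \mathbf{1}_{\{X\leq 2\delta ^{\theta /2}\}}+(N-1)\kappa X\zeta .
\end{equation*}
For $s\geq s_{1}$, the integral of $\chi F$ over $\{X\leq 2\delta ^{\theta /2}\}$ is at most $C\delta ^{\theta /2}/s_{1}$. Hence, for small $\delta $,
\begin{equation*}
I\leq J+(N-1)\kappa R+1\qquad \text{on }[T_{0},T_{1}].
\end{equation*}
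By Proposition \ref{plow} and (\ref{Jup}),
\begin{equation*}
(N-1)\kappa R(T)\geq (q_{\eta }m_{0}\ell -Z)T-C
\end{equation*}
almost everywhere on that interval. Insert this into (\ref{ode}), integrate, and use $J\geq 0$. We obtain
\begin{equation*}
0\leq C(1+T_{1})-\frac{c_{2}}{2(N-1)\kappa }(q_{\eta }m_{0}\ell -Z)\,T_{1}^{2},
\end{equation*}
where $C$ does not depend on $T_{1}$. As $T_{1}$ is arbitrary, $q_{\eta }\ell \leq f_{\ast }+\eta $. Letting $\eta \rightarrow 0$ gives
\begin{equation*}
\frac{\lambda (1+\kappa )}{1+\kappa \lambda }\leq 1+\frac{\beta }{N\kappa }.
\end{equation*}
This rearranges to $(\lambda -1)(N-\beta )\leq \beta (1+\kappa )/\kappa $. Since $(1+\kappa )/\kappa =(N-1)/(p-1)$,
\begin{equation*}
(p-1)(\lambda -1)\leq \frac{(N-1)\beta }{N-\beta }.
\end{equation*}
As $N\downarrow n$ the right hand side tends to $D(n,p)-(n-1)$.
\end{proof}

\section{Dimension of $p$-harmonic measure}

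\label{sdim}We can now state the main result in full.

\begin{theorem}
\label{tmain}Let $n\geq 2$ and $1<p\leq n$, and let $\mu $ be a $p$-harmonic measure in an open subset of $\R^{n}$. Then for every $\alpha >D(n,p)$
\begin{equation}
\limsup_{r\rightarrow 0}\frac{\mu (B(x,r))}{r^{\alpha }}=\infty \qquad \text{for }\mu \text{-almost every }x.  \label{dens}
\end{equation}
Consequently
\begin{equation*}
\dim \mu \leq D(n,p)=\frac{n(n-1)}{n-(1-p/n)^{n-1}}.
\end{equation*}
\end{theorem}

\begin{corollary}
\label{cmain}1. Harmonic measure of any domain has dimension at most $27/13$ in $\R^{3}$, at most $96/31$ in $\R^{4}$, and less than $n-1+e^{-2}$ in every $\R^{n}$, $n\geq 3$.\newline
2. In the plane (\ref{plane}) holds.\newline
3. For $1<p<n$ the supremum $S(n,p)$ of the dimensions of $p$-harmonic measures in $\R^{n}$ satisfies
\begin{equation*}
n-1\leq S(n,p)<n-1+\left( 1-\frac{p}{n}\right) ^{n-1}.
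\end{equation*}
In particular $S(n,p)\rightarrow n-1$ as $p\uparrow n$.
\end{corollary}

Indeed, with $y=(1-p/n)^{n-1}$ we have $D(n,p)-(n-1)=(n-1)y/(n-y)<y$ for $p<n$. For $p=2$ we have $y\leq e^{-2}$, because $\log \frac{n}{n-2}\geq \frac{2}{n-1}$. The lower bound in 3 is given by a half space.

\begin{remark}
By \cite{BL}, $S(2,p)>1$ for every $1<p<2$. So in the plane $S(2,p)-1$ is positive below the exponent $2$, and by (\ref{plane}) it is at most $(2-p)/(2+p)$.
\end{remark}

To apply Theorem \ref{torder} we have to pass from a bound on $\mu $ to a bound on $u$. For $p=2$ this is Jensen's formula. In general we use the following estimate of Kilpel\"{a}inen and Mal\'{y} \cite[Theorem 1.6]{KM}. If $h\geq 0$ is $p$-superharmonic in $B(x,3r)$ and $\mu =-\Delta _{p}h$, then
\begin{equation}
h(x)\leq C_{2}\inf_{B(x,r)}h+C_{2}\int_{0}^{2r}\left( \frac{\mu (B(x,t))}{t^{n-p}}\right) ^{\frac{1}{p-1}}\frac{dt}{t},  \label{km}
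\end{equation}
with $C_{2}=C_{2}(n,p)\geq 1$.

\begin{lemma}
\label{lgrow}Let $u\geq 0$ be a subsolution with $u(x)=0$, let $\lambda >0$ and $\alpha =n-p+(p-1)\lambda $. If $\mu (B(x,r))=O(r^{\alpha })$ as $r\rightarrow 0$, then
\begin{equation*}
M(r):=\sup_{B(x,r)}u=O(r^{\lambda }).
\end{equation*}
\end{lemma}

\begin{proof}
Applying (\ref{km}) to $h=M(3r)-u$ gives, for all $r$ below some $r_{0}$,
\begin{equation}
M(r)\leq (1-1/C_{2})M(3r)+Cr^{\lambda }.  \label{step}
\end{equation}
Suppose that $M(r)/r^{\lambda }$ is unbounded. Choose $r_{j}\in \lbrack 1/j,r_{0}]$ at which this ratio is at least half of its supremum over that interval. Then $r_{j}\rightarrow 0$ and $M(r_{j})/r_{j}^{\lambda }\rightarrow \infty $. Moreover $M(kr_{j})\leq 2k^{\lambda }M(r_{j})$ for $1\leq k\leq r_{0}/r_{j}$.

The functions $u_{j}(y)=u(x+r_{j}y)/M(r_{j})$ are thus locally uniformly bounded subsolutions. Their Riesz measures give $B_{k}$ a mass of at most $Ck^{\alpha }(r_{j}^{\lambda }/M(r_{j}))^{p-1}$, which tends to zero. By Lemma \ref{lstd}, a subsequence converges in $L_{loc}^{p}$ to a non-negative $p$-harmonic function on $\R^{n}$. By Harnack's inequality the limit is a constant $c$.

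Lemma \ref{lstd}.2 with $M=c$ now shows that $\sup_{B_{k}}u_{j}\rightarrow c$ for every $k$. Taking $k=1$ gives $c=1$. Dividing (\ref{step}) at $r=r_{j}$ by $M(r_{j})$, we get $1\leq 1-1/C_{2}$ in the limit, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{tmain}]
Let $\alpha >D(n,p)$ and define $\lambda >0$ by $\alpha =n-p+(p-1)\lambda $. Suppose that the upper limit in (\ref{dens}) is finite on a set of positive measure. We have $u=0$ at $\mu $-almost every point. So by Lemma \ref{lgrow} one of the relatively closed sets
\begin{equation*}
\left\{ x\in O:\ B(x,1/k)\subset O,\ \sup_{B(x,t)}u\leq kt^{\lambda }\text{ for all }0<t<1/k\right\} ,\qquad k\in \mathbb{N},
\end{equation*}
has positive measure. It contains a compact set $E$ of positive measure, and Theorem \ref{torder} gives $\alpha \leq D(n,p)$. This contradiction proves (\ref{dens}).

The set of points where the upper limit in (\ref{dens}) is infinite has zero $\mathcal{H}^{\alpha }$ measure (cf. \cite[Theorem 6.9]{Mat}). Hence $\dim \mu \leq \alpha $ for every $\alpha >D(n,p)$.
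\end{proof}

\end{document}
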